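\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{conj}{Conjecture}

\newcommand{\head}[1]{\smallskip\noindent{\bf #1.}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Rng{Rng}
\DeclareMathOperator\Var{Var}
\DeclareMathOperator\diam{diam}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Res{Res}

\title{Random Homomorphisms on Vertex-Transitive Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

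\begin{document}

\begin{abstract}
We study uniformly random graph homomorphisms to $\Z$ on arbitrary connected vertex-transitive bipartite graphs whose degree exceeds an absolute constant. For a graph $G$ on $n$ vertices, we show that a phase transition occurs when $n/\diam(G)$ is of order $\log n$. Below this scale the range of the homomorphism is at least a power of $n$. Above it the variance is bounded, and the range has the order of the radius of a ball of volume $\log n$. In particular, if the degree is at least $C\log n$ then the homomorphism typically takes exactly three values. This confirms, for all vertex-transitive graphs, a suggestion of Benjamini, Yadin and Yehudayoff.

For infinite vertex-transitive bipartite graphs of large degree, we prove that the model is localized if and only if the volume growth is not linear. None of the results assumes expansion or a lattice structure.
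\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E)$ be a connected bipartite graph. A \emph{homomorphism} on $G$ is a function $f\colon V\to\Z$ whose values at adjacent vertices differ by exactly one. For finite $G$ and $v_0\in V$, let $\Hom(G,v_0)$ be the set of homomorphisms vanishing at $v_0$. A uniform sample from this set is a simple random walk when $G$ is a path. The general model goes back to Benjamini, H\"aggstr\"om and Mossel \cite{BHM}. Its basic problem is to read off, from the geometry of $G$, the variance of $f$ and the size of its \emph{range} $\Rng(f):=f(V)$.

Benjamini, Yadin and Yehudayoff \cite{BYY} proved that the range is unbounded on $n$-vertex graphs of degree $o(\log n)$, and suggested that it may be bounded when the degree is super-logarithmic. They verified this for blow-ups of a cycle and proposed a second test case: the $n$-cycle $T_{n,d}$ with edges between all vertices at odd distance at most $2d+1$. Peled and Spinka \cite{PS} solved this case. They showed that the range typically has size $3$ when $d-\log_2n\to\infty$, and has order $\sqrt{n2^{-d}}$ when $d-\log_2 n\to-\infty$.

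Flatness is known for several other families. Kahn \cite{Kahn} proved that the range is bounded on the hypercube, and Galvin \cite{Gal} that it is typically at most $5$. Peled \cite{Pel} treated high-dimensional lattices and tori. Expanders of large degree were studied in \cite{PSY,KLP,DP}, where Dong and Park \cite{DP} also obtained the bound $5$ for the middle layers of the hypercube. Heller and Spinka \cite{HS} characterized localization on trees. Each of these works relies on expansion or on the particular structure of the graph.

We prove a theorem for \emph{all} vertex-transitive graphs of degree larger than an absolute constant. The parameter which governs the transition is the \emph{width}
\[ w:=\frac{n}{\diam(G)} .\]
If $w\le\frac12\log n$ then the range is at least a power of $n$. If $w\ge C\log n$ then the variance is bounded, and we determine the range up to a constant factor. The width is at least a third of the degree, and the suggestion of \cite{BYY} follows for vertex-transitive graphs in a strong form: degree $C\log n$ forces exactly three values. On infinite graphs we show that linear volume growth is the only obstruction to localization. The same scale $w\asymp\log n$ was found by Hutchcroft and Tointon \cite{HT} for Bernoulli percolation on transitive graphs of bounded degree.

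Neither hypothesis can be dropped. The model delocalizes on $\Z^2$ \cite{CPST}, so the degree must be large. There are also regular graphs of degree of order $\sqrt n$ on which the variance is unbounded (see Section~\ref{sec:deloc}).

The idea of the proof is as follows. A level surface of $f$ bounds a set of the form $X\cup N(X)$, where $X$ lies in one bipartition class and $N(X)$ is its neighborhood. The cost of the surface should be exponential in the \emph{defect} $\kappa=|N(X)|-|X|$. Two features of $\Z^d$ are used to turn this into a Peierls argument, and both are missing here.

First, level surfaces in $\Z^d$ are connected, which allows one to count them. In a general graph they may fall into many distant parts. We observe that every invariant weighting of the edges, with total weight $\sigma$ at each vertex, gives the surface weight exactly $\sigma\kappa$. So a sparse invariant random tree crosses the surface far fewer than $\kappa$ times. With the matrix-tree theorem, this yields a coarse description of the surface at a small fraction of its cost.

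Second, in $\Z^d$ a surface is erased by translating its interior by one step, which exchanges the two bipartition classes. A transitive graph need not have such an automorphism of bounded displacement. We use instead that the logarithm of the partition function is supermodular. Averaging over all automorphisms then compares the partition functions of the two classes up to a small boundary term.

The argument has the inductive form of Pirogov--Sinai theory \cite{Zah}, though it needs no cluster expansion. Coarse descriptions are refined by Sapozhenko's container method \cite{Sap,Gal}, with an improvement of Kahn and Park \cite{KP}. Counting cuts through the spanning trees that seldom cross them is an idea of Karger \cite{Kar}, and our use of effective resistance is inspired by Easo, Severo and Tassion \cite{EST}. Related questions for independent sets were studied on Abelian Cayley graphs in \cite{PY} and on regular bipartite graphs in \cite{HP}.

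\section{Main Results}

All graphs $G$ are simple, connected, locally finite and bipartite, with classes $V_0$ and $V_1$. We write $B(x,r)$ for the ball of radius $r$ about $x$. When $G$ is vertex-transitive, $\Delta$ is its degree and
\[ \beta(r):=|B(x,r)|,\qquad \Psi(t):=\sum_{s=1}^t\frac{\beta(s)}{s}. \]
Note that $\Psi(1)=\Delta+1$ and $\Psi(2r)\ge\beta(r)/2$.

\subsection{Homomorphisms on finite graphs}
Here $G$ has $n$ vertices and width $w$, and $f$ is uniform in $\Hom(G,v_0)$.

\head{The supercritical regime}
Our main theorem concerns graphs of at least logarithmic width.

\begin{thm}\label{thm:super}
There exist absolute constants $\Delta_0,C_0,c>0$ such that the following holds. Let $G$ be vertex-transitive with $\Delta\ge\Delta_0$ and $w\ge C_0\log n$. Then for all $x,y\in V$ and integers $t\ge1$,
\begin{align*}
\Pr\big(|f(x)-f(y)|>2t\big)&\le 2e^{-c\Psi(t)}+2n^{-3},\\
\Pr\big(|\Rng(f)|>2t+1\big)&\le ne^{-c\Psi(t)}+n^{-2}.
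\end{align*}
Moreover, there is an integer $m(f)$ such that $\Pr(|f(x)-m(f)|>1)\le e^{-c\Delta}$ for all $x\in V$.
\end{thm}

In particular, $\Var(f(x))$ is bounded by an absolute constant. The last assertion is a statement of long-range order, since one of the two classes can use only one of three consecutive values. The case $t=2$ shows that the range is typically at most $5$ when, in addition, $\beta(2)\ge C\log n$. This includes the hypercube and its middle layers.

\begin{cor}\label{cor:three}
There exist absolute constants $C,c>0$ such that every vertex-transitive $G$ with $\Delta\ge C\log n$ satisfies
\[ \Pr\big(|\Rng(f)|=3\big)\ge1-e^{-c\Delta}. \]
\end{cor}

\begin{cor}\label{cor:range}
Let $\rho:=\min\{r\ge1 \mid \beta(r)\ge\log n\}$. There exist absolute constants $C,c>0$ such that, along any sequence of graphs as in Theorem~\ref{thm:super},
\[ \Pr\big(c\rho\le|\Rng(f)|\le C\rho\big)\xrightarrow[n\to\infty]{}1. \]
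\end{cor}

\head{The subcritical regime}
The assumption on the width is sharp up to the value of $C_0$. This direction needs no symmetry.

\begin{thm}\label{thm:sub}
There exists an absolute constant $C$ such that for every finite $G$ and $t\ge1$,
\[ \max_{x,y\in V}\Var\big(f(x)-f(y)\big)\ge \frac{n4^{-w}}{w}\quad\text{and}\quad \Pr\big(|\Rng(f)|\le t\big)\le Ct\sqrt{\frac{w4^w}{n}}. \]
Thus, if $w\le\frac12\log n$ then $|\Rng(f)|>n^{1/10}$ with probability tending to one as $n\to\infty$.
\end{thm}

The graph $T_{n,d}$ has width of order $d$. Our theorems locate its transition up to a constant factor. They do not recover the exact constant or the critical window found in \cite{PS}.

\subsection{Homomorphisms on infinite graphs}
Let $U$ be a finite proper subset of $V_i$. Let $Z(U)$ be the number of restrictions to $U\cup N(U)$ of homomorphisms vanishing on $V_i\setminus U$. Under the measure $\Pr_U$, the homomorphism $f$ vanishes on $V_i\setminus U$, its restriction to $U\cup N(U)$ is uniform, and its remaining values are independent uniform signs. We use this notation for finite graphs too. An infinite graph is \emph{localized} if, for each $x$, the laws of $f(x)$ under the measures $\Pr_U$ form a tight family.

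A vertex-transitive graph has \emph{linear growth} if $\beta(r)=O(r)$. Unimodularity is recalled in Section~\ref{sec:prelim}. It holds for all Cayley graphs and all transitive graphs of subexponential growth.

\begin{thm}\label{thm:infinite}
There exist absolute constants $\Delta_0,c>0$ such that an infinite vertex-transitive $G$ with $\Delta\ge\Delta_0$ is localized if and only if it does not have linear growth. In the localized case, if $G$ is unimodular, then for all $U$, $x$ and integers $t\ge1$,
\[ \Pr_U\big(|f(x)|>t\big)\le e^{-c\Psi(t)}. \]
\end{thm}

The theorem includes recurrent graphs, such as the two-dimensional analogue of $T_{n,d}$ with a fixed large $d$. The non-unimodular case is a consequence of the following simpler fact, valid in every degree.

\begin{prop}\label{prop:exp}
Let $G$ be vertex-transitive with $\lambda:=\lim_r\beta(r)^{1/r}>1$. Then $\Pr_U(|f(x)|\ge s+2)\le\lambda^{-2s}$ for all finite $U\subset V_0$, $x\in V_0$ and integers $s\ge1$.
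\end{prop}

\noindent{\bf Policy on constants:} The letters $C$ and $c$ stand for positive absolute constants, which need not be the same at each appearance. Logarithms are natural unless a base is shown.

\section{Preliminaries}\label{sec:prelim}

We begin with three known facts about homomorphisms.

\begin{thm}\label{thm:known}
Let $G$ be finite and let $f$ be uniform in $\Hom(G,v_0)$.
\begin{enumerate}[(a)]
\item \cite[Proposition 2.3]{BHM} Any two increasing functions of $|f|$ are non-negatively correlated.
\item \cite[Proposition 2.1]{Kahn} The law of $f(x)$ is log-concave on the integers of the appropriate parity.
\item \cite{BYY} There is an absolute $c>0$ such that, if all balls of radius $r=r(n)$ have at most $c\log n$ vertices, then $\Pr(|\Rng(f)|\le r)\to0$ as $n\to\infty$.
\end{enumerate}
\end{thm}

Part (a) applies to $\Pr_U$, after identifying the vertices of $V_i\setminus U$. For $U'\subset U$, conditioning $\Pr_U$ on $f\equiv0$ on $U\setminus U'$ gives $\Pr_{U'}$. Hence $|f|$ is stochastically increasing in $U$. Define
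\[ \Phi(U):=-\log\Pr_U(f\equiv0\text{ on }U)=\log\frac{Z(U)}{2^{|N(U)|}},\qquad \eps(U):=\max_{v\in U}\big(-\log\Pr_U(f(v)=0)\big), \]
with $\eps(\emptyset):=0$. Then $\Phi(U)-\Phi(U\setminus A)=-\log\Pr_U(f\equiv0\text{ on }A)$ for $A\subset U$. By (a), the function $\eps$ is increasing, and for $A,A'\subset U$,
\begin{align}
\Phi(U)-\Phi(U\setminus A)&\le\eps(U)|A|,\label{eq:pin}\\
\Phi(A\cup A')+\Phi(A\cap A')&\ge\Phi(A)+\Phi(A').\label{eq:supermod}
\end{align}
Also, $\Phi$ is invariant under automorphisms, and is additive over sets with no common neighbor.

The next result is used only for delocalization. Floors and ceilings are taken coordinatewise.

\begin{thm}[Discrete Pr\'ekopa--Leindler inequality \cite{KL,HKS}]\label{thm:PL}
Let $\Omega_1,\Omega_2,\Omega\subset\Z^m$ be finite. If $\lfloor\frac{a+b}2\rfloor,\lceil\frac{a+b}2\rceil\in\Omega$ for all $a\in\Omega_1$ and $b\in\Omega_2$, then $|\Omega_1||\Omega_2|\le|\Omega|^2$.
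\end{thm}

For the rest of this section $G$ is vertex-transitive, and $n=\infty$ is allowed. Packing balls of radius $s$ along a geodesic gives
\begin{equation}\label{eq:pack}
\beta(r)\ge\frac{r+1-s}{2s+1}\,\beta(s)\qquad\text{whenever }\beta(r)<n.
\end{equation}
The only deep input on transitive graphs is the following theorem of Tessera and Tointon, which we apply with $a=3/2$ and $a=5/2$.

\begin{thm}[{\cite[Corollary 1.5]{TT}}]\label{thm:TT}
For each $a>0$ there are $r_1(a)$ and $C(a)$ with the following property. If a connected, locally finite, vertex-transitive graph satisfies $\beta(r)\le r^a$ for some $r\ge r_1(a)$, then $\beta(m)\le C(a)(m/r)^{\lfloor a\rfloor}\beta(r)$ for all $m\ge r$.
\end{thm}

Fix an absolute integer $r_1\ge\max\{5,r_1(3/2),r_1(5/2)\}$ and let
\[ r_0:=\inf\{r\ge r_1\mid \beta(r)\le r^{5/2}\}\in\mathbb N\cup\{\infty\}. \]
Write $\cE(u):=\sum_{xy\in E}(u(x)-u(y))^2$. The \emph{resistance} $\Res(x,y)$ is the supremum of $(u(x)-u(y))^2/\cE(u)$ over non-constant $u$ that are constant outside a finite set. The proof of the next lemma uses the spectral embedding of Lyons and Oveis Gharan \cite{LOG}.

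\begin{lemma}\label{lem:res}
If $d(x,y)\le r_0$ then $\Res(x,y)\le C$.
\end{lemma}
\begin{proof}
Let $P_I$ be the spectral projections of the graph Laplacian, and set $\nu(I):=P_I(x,x)$ and $\nu_{xy}(I):=\|P_I(\delta_x-\delta_y)\|^2$. By transitivity, $\sum_{y\sim x}\nu_{xy}(I)=2\int_I\lambda\,d\nu(\lambda)$. The triangle inequality then gives
\[ d\nu_{xy}(\lambda)\le\min\{4,\,2d(x,y)^2\lambda\}\,d\nu(\lambda). \]
Take $I=[0,\lambda]$. It follows that $P_I(x,y)\ge\nu(I)/2$ when $d(x,y)\le(2\lambda)^{-1/2}$. Since $\sum_yP_I(x,y)^2=\nu(I)$, we get $\nu([0,\lambda])\le4/\beta((2\lambda)^{-1/2})$. Thus, with $d=d(x,y)$,
\[ \Res(x,y)\le\int\min\{4/\lambda,2d^2\}\,d\nu(\lambda)\le\int_0^{2d^2}\frac{4\,ds}{\beta(\sqrt{s/8})}. \]
This is bounded, because $\beta(r)\ge\max\{1,cr^{5/2}\}$ for $r<r_0$.
\end{proof}

The graph $G$ is \emph{unimodular} if Haar measure on $\Aut(G)$ can be normalized so that $\{\gamma\mid\gamma x=y\}$ has mass one for all $x,y$. In this case the mass-transport principle holds: $\sum_yF(x,y)=\sum_yF(y,x)$ for every invariant $F\ge0$. Finite transitive graphs are unimodular, and non-unimodular ones have exponential growth. See \cite[Chapter 8]{LP}.

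\section{Localization}\label{sec:loc}

In this section we prove the localization results, assuming Proposition~\ref{prop:cont}, whose proof is the subject of Section~\ref{sec:count}. Unless stated otherwise, in both sections $G$ is vertex-transitive and unimodular with $\Delta\ge\Delta_0$, and is either finite with $w\ge C_0\log n$, or infinite and not of linear growth. We first fix a large absolute constant $L$, and then take $C_0$ and $\Delta_0$ large in terms of $L$. The constants $C,c$ do not depend on these choices. Everything said about $V_0$ applies equally to $V_1$.

\subsection{Definitions}
For $X\subset V_0$ write
\[ D(X):=X\cup N(X),\qquad K(X):=V\setminus D(X),\qquad X^\circ:=\{v\in V_1\mid N(v)\subset X\}. \]
If $G$ is infinite, an \emph{exterior} is a cofinite set whose connected components are all infinite. If $G$ is finite, it is a connected set of at least $n^{1/4}$ vertices. We call $X$ \emph{full} if $K(X)$ is an exterior, and \emph{admissible} if it is contained in a full set. An exterior has no isolated vertices, so a full set $X$ is determined by $N(X)$.

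A \emph{contour} is a non-empty full set $X$ with $D(X)$ connected. Its \emph{sides} are $D(X)$ and $K(X)$, its \emph{cut} $\Pi(X)$ is the set of edges between them, and its \emph{defect} is
\[ \kappa:=|N(X)|-|X|. \]
We say that $\kappa$ is \emph{long} if $G$ is finite and $\kappa\ge L\log n$.

\begin{lemma}\label{lem:fill}
\begin{enumerate}[(a)]
\item Let $Y\subset V_0$ be finite and non-empty, and let an exterior $K$ be a union of components of $V\setminus N(Y)$. Then $X:=V_0\setminus K$ contains $Y$ and has $K(X)=K$. If $D(Y)$ is connected then $X$ is a contour.
\item If $\Lambda$ is full and non-empty then $\Lambda^\circ$ is full and $|\Lambda^\circ|<|\Lambda|$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The vertices of $Y$ are isolated in $V\setminus N(Y)$, so $Y\subset X$. A vertex of $V_1\setminus N(Y)$ lies in the same component as all its neighbors. Hence $N(X)=V_1\setminus K$. Finally, every component of $V\setminus N(Y)$ is adjacent to $N(Y)$.

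(b) We have $K(\Lambda)\subset K(\Lambda^\circ)$. Each vertex of $K(\Lambda^\circ)\cap V_1$ has a neighbor in $V_0\setminus\Lambda\subset K(\Lambda)$, and each vertex of $K(\Lambda^\circ)\cap V_0$ has all its neighbors in $K(\Lambda^\circ)$. So $K(\Lambda^\circ)$ is an exterior. The inequality holds since $G$ is regular and connected and $N(\Lambda^\circ)\subset\Lambda$.
\end{proof}

Fix $x\in V$. A \emph{droplet at $x$} is a pair $(X,g)$, where $X$ is a contour with $x\in D(X)$ and $g$ is the restriction to $D(X)$ of a homomorphism vanishing on $V_0\setminus X$, such that
\begin{itemize}
\item the \emph{height} $|g(x)|$ is at least $2$, and
\item the component of $x$ in $\{g\ne0\}$ contains every vertex of $D(X)$ adjacent to $K(X)$.
\end{itemize}
The droplet \emph{occurs} in $f$ \emph{at level $k$} if $f=g+k$ on $D(X)$ and $f=k$ on the vertices of $K(X)$ adjacent to $D(X)$.

Droplets arise as follows. Suppose that $|f(x)-k|\ge2$ and that $f-k$ is even on $V_0$. The component $Q$ of $x$ in $\{f\ne k\}$ equals $D(Q\cap V_0)$. If $Q$ is finite, then by Lemma~\ref{lem:fill}(a) any exterior that is a union of components of $V\setminus Q$ defines a droplet at $x$ which occurs at level $k$.

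\subsection{Main lemmas}
Let $\omega\colon E\to[0,\infty)$ be invariant under $\Aut(G)$. By transitivity, $\sigma:=\sum_{e\ni v}\omega(e)$ does not depend on $v$. The edges meeting $N(X)$ are those meeting $X$ together with those of $\Pi(X)$. Therefore
\begin{equation}\label{eq:flux}
\sum_{e\in\Pi(X)}\omega(e)=\sigma\kappa .
\end{equation}
For instance, $|\Pi(X)|=\Delta\kappa$. The point of \eqref{eq:flux} is that no factor of $\Delta$ is lost when $\omega$ is concentrated on a few orbits of edges. We first combine it with the averaging argument of Coulhon and Saloff-Coste \cite{CSC}.

\begin{lemma}\label{lem:iso}
Every contour $X$ has $\kappa\ge\Delta/28$. If $\kappa$ is not long then $|D(X)|\le C\kappa^3$, and $\kappa\ge\beta(s)/(28s)$ whenever $D(X)$ contains a ball of radius $s\ge1$.
\end{lemma}
\begin{proof}
Let $A$ be the smaller side and let $r$ be minimal with $\beta(r)\ge2|A|$. Let each $v\in V$ choose a uniform point of $B(v,r)$ and a uniform geodesic to it. Let $\omega(e)$ be the expected number of these paths that use $e$. By mass transport, $\sigma\le2r$. A path from $A$ ends outside $A$ with probability at least $1/2$, so \eqref{eq:flux} gives
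\begin{equation}\label{eq:iso}
\kappa\ge|A|/(4r).
\end{equation}
We have $\beta(r-1)<2|A|$. So if $|A|\ge\beta(s)$, then \eqref{eq:pack} gives $r\le7s|A|/\beta(s)$, and hence $\kappa\ge\beta(s)/(28s)$. Both sides contain a ball of radius one, which proves the first claim.

If $r-1<r_1$ or $\beta(r-1)>(r-1)^{3/2}$, then $r\le C|A|^{2/3}$, and $|A|\le C\kappa^3$ by \eqref{eq:iso}. Otherwise, Theorem~\ref{thm:TT} gives $\beta(m)\le Cm|A|/r\le Cm\kappa$ for all $m\ge r$. Then $G$ is finite and $\kappa\ge cw$, so $\kappa$ is long. Finally, if $G$ is finite and $\kappa$ is not long, then $|A|\le C(L\log n)^3<n^{1/4}$, so that $A=D(X)$.
\end{proof}

The next lemma replaces the translation of the interior of a contour.

\begin{lemma}\label{lem:bulk}
Let $X\subset V_0$ be a contour with defect $\kappa$, and let $U$ be a finite non-empty proper subset of $V_1$. Then
\[ \Phi(X)\ge\frac{|X|}{|U|}\,\Phi(U)-\eps(U)\Delta^2\kappa. \]
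\end{lemma}
\begin{proof}
Enumerate $U=\{u_1,u_2,\dots\}$ and give $u_j$ the mass $\Phi(\{u_1,\dots,u_j\})-\Phi(\{u_1,\dots,u_{j-1}\})$. This defines a measure $\phi_U$ on $U$ of total mass $\Phi(U)$. By \eqref{eq:supermod}, $\phi_U(A)\ge\Phi(A)$ for all $A\subset U$. Define $\phi_X$ in the same way.

Let $X'$ be the set of vertices of $X$ that share a neighbor with a vertex of $V_0\setminus X$. Then $|X'|\le\Delta|\Pi(X)|=\Delta^2\kappa$. For an automorphism $\gamma$ with $\gamma U\subset V_0$, put $A:=U\cap\gamma^{-1}X$ and $A':=U\cap\gamma^{-1}X'$. The sets $A\setminus A'$ and $U\setminus A$ have no common neighbor, so by \eqref{eq:pin},
\[ \Phi(U)\le\Phi(A\setminus A')+\Phi(U\setminus A)+\eps(U)|A'|\le\phi_X(\gamma A)+\phi_U(U\setminus A)+\eps(U)|A'|. \]
That is,
\[ \phi_U(U\cap\gamma^{-1}X)\le\phi_X(X\cap\gamma U)+\eps(U)\,|X'\cap\gamma U|. \]
For all other automorphisms both sides vanish. Integrating over $\gamma$ gives
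\[ |X|\Phi(U)\le|U|\Phi(X)+\eps(U)|U||X'|.\qedhere \]
\end{proof}

Let $\cA$ be a non-empty family of contours with the same defect. A \emph{container} for $\cA$ is a pair $(S,a)$, with $S\subset V_0$ and $a\ge0$, such that
\[ X\subset S\quad\text{and}\quad |S|+a\le|N(X)|\qquad\text{for all }X\in\cA. \]
Let $\cX(x,\kappa)$ be the family of contours $X\subset V_0$ with defect $\kappa$ and $x\in D(X)$.

\begin{prop}\label{prop:cont}
The family $\cX(x,\kappa)$ can be partitioned into subfamilies $\cA$ having containers $(S_\cA,a_\cA)$ such that $\sum_\cA2^{-a_\cA}\le2^{-\kappa/200}$.
\end{prop}

The droplets that share a container can be counted together.

\begin{lemma}\label{lem:peierls}
Let $(S,a)$ be a container for $\cA\subset\cX(x,\kappa)$, let $U:=S^\circ$, and suppose that $\eps(U)\le\Delta^{-3}$. Then for $t\ge1$,
\[ \sum_{(X,g)}\frac1{Z(X)}\le2^{1-a}e^{2\kappa/\Delta}\,\Pr_U\big(|f(x)|>t-1\big), \]
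where the sum is over droplets at $x$ with $X\in\cA$ and height greater than $t$.
\end{lemma}
\begin{proof}
At the price of a factor $2$, assume that $g(x)>0$. Then $g=1$ on the vertices of $D(X)$ adjacent to $K(X)$. Extend $g$ to a homomorphism $\hat g$ by the value $0$ on $K(X)\cap V_0$ and the value $1$ on $K(X)\cap V_1$.

The droplet can be recovered from $\hat g$. Indeed, let $Q$ be the component of $x$ in $\{\hat g\ne0\}$. Then $K(X)$ is a union of components of $V\setminus Q$, and it contains $V_0\setminus S$. Each component of $K(X)$ meets $V_0\setminus S$, since $S$ is a finite proper subset of $V_0$. So $K(X)$ is the union of the components of $V\setminus Q$ that meet $V_0\setminus S$.

The homomorphism $\hat g-1$ vanishes on $V_1\setminus U$, exceeds $t-1$ at $x\in S\cup U$, and is determined by its values on $S\cup U$. As $N(U)\subset S$, the number of droplets with $g(x)>t$ is at most
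\[ 2^{|S|}e^{\Phi(U)}\,\Pr_U\big(|f(x)|>t-1\big). \]
On the other hand, $Z(X)\ge2^{|S|+a}e^{\Phi(X)}$. We have $|U|\le|S|\le|X|+\kappa$, and $\Phi(U)\le\eps(U)|U|$ by \eqref{eq:pin}. Hence Lemma~\ref{lem:bulk} gives
\[ \Phi(U)-\Phi(X)\le\eps(U)(1+\Delta^2)\kappa\le2\kappa/\Delta, \]
a bound which is trivial when $U=\emptyset$.
\end{proof}

\subsection{Proof of theorems}
A droplet at $x$ of height greater than $t$ has $B(x,t)\subset D(X)$. By Lemma~\ref{lem:iso}, its defect is at least
\[ \kappa_t:=\max\Big\{\frac\Delta{28},\ \min\Big\{\frac{\beta(t)}{28t},\,L\log n\Big\}\Big\}. \]
Put $\eta_t:=2^{-\kappa_t/500}$. Since $\Delta_0$ and $L$ are large,
\begin{equation}\label{eq:eta}
\sum_{\kappa\ge\kappa_t}4\cdot2^{-\kappa/400}e^{2\kappa/\Delta}\le\eta_t,\qquad \eta_1\le e^{-c\Delta},\qquad \eta_1\cdots\eta_t\le e^{-c\Psi(t)}+n^{-3}.
\end{equation}

\begin{prop}\label{prop:zero}
For every admissible set $U$, in either class, we have $\eps(U)\le\Delta^{-3}$ and
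\[ \Pr_U\big(|f(x)|>t\big)\le\eta_1\cdots\eta_t,\qquad x\in V,\ t\ge0. \]
\end{prop}
\begin{proof}
The first claim follows from the second with $t=1$. By monotonicity it suffices to treat full sets $\Lambda$, and we use induction on $|\Lambda|$. The cases $\Lambda=\emptyset$ and $t=0$ are trivial.

Let $f$ have law $\Pr_\Lambda$ and suppose that $|f(x)|>t\ge1$. The component $Q$ of $x$ in $\{f\ne0\}$ lies in $D(\Lambda)$. The components of $V\setminus Q$ that meet $K(\Lambda)$ form an exterior. So a droplet $(X,g)$ at $x$, with $X\subset\Lambda$ and height greater than $t$, occurs at level $0$. Conditioning on the values of $f$ on $K(X)$ shows that a given such droplet occurs with probability at most $1/Z(X)$.

Apply Proposition~\ref{prop:cont}, keep only the contours contained in $\Lambda$, and intersect each $S_\cA$ with $\Lambda$. Then $S_\cA^\circ\subset\Lambda^\circ$, so by Lemma~\ref{lem:fill}(b) and the induction hypothesis both claims hold for $S_\cA^\circ$. Lemma~\ref{lem:peierls} and \eqref{eq:eta} now give
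\[ \Pr_\Lambda\big(|f(x)|>t\big)\le\sum_{\kappa\ge\kappa_t}2\cdot2^{-\kappa/200}e^{2\kappa/\Delta}\,\eta_1\cdots\eta_{t-1}\le\eta_1\cdots\eta_t.\qedhere \]
\end{proof}

\head{Finite graphs}
Here there is no boundary, and we look at each level surface from its smaller side.

\begin{proof}[Proof of Theorem~\ref{thm:super}]
Let $J_t(x)$ be the event that some droplet $(X,g)$ at $x$ with height greater than $t$ and $|K(X)|\ge n/2$ occurs in $f$, at any level and with $X$ in either class. We claim that
\begin{equation}\label{eq:either}
f(x)-f(y)>2t\quad\text{implies}\quad J_t(x)\cup J_t(y).
\end{equation}
Choose $k$ with $f(x)>k+t$ and $f(y)\le k-t$. Let $Q$ be the component of $x$ in $\{f>k\}$ and let $K$ be the component of $y$ in $V\setminus Q$. If $|K|\ge n/2$ then $J_t(x)$ holds. Otherwise, $V\setminus K$ is a connected set of more than $n/2$ vertices, disjoint from the component of $y$ in $\{f<k+1\}$. Then $J_t(y)$ holds, at level $k+1$.

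Next we show that
\begin{equation}\label{eq:J}
\Pr(J_t(x))\le\eta_1\cdots\eta_t.
\end{equation}
The law of $f$ modulo constants does not depend on $v_0$. Taking $v_0\in K(X)$, we see that a given droplet again occurs with probability at most $1/Z(X)$. Apply Proposition~\ref{prop:cont} and keep only the contours with $|K(X)|\ge n/2$. We arrange that each $V\setminus S_\cA$ contains a connected set of at least $n^{1/4}$ vertices. Then $S_\cA^\circ$ is admissible, by Lemma~\ref{lem:fill}(a).

If $\kappa<n^{1/3}$, this holds already. Indeed, $|S_\cA\setminus X|\le\kappa$ for $X\in\cA$, so $K(X)\setminus S_\cA$ has at least $n/2-\kappa$ vertices and at most $\Delta\kappa\le28n^{2/3}$ components. If $\kappa\ge n^{1/3}$, choose a connected set $K_0\subset K(X)$ of size $\lceil n^{1/4}\rceil$ for each $X$. Subdivide $\cA$ according to $K_0$ and remove $K_0$ from $S_\cA$. This multiplies $\sum2^{-a_\cA}$ by at most $n^{\lceil n^{1/4}\rceil}\le2^{\kappa/400}$. Now \eqref{eq:J} follows from Lemma~\ref{lem:peierls}, Proposition~\ref{prop:zero} and \eqref{eq:eta}, after summing over the two classes.

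The two displayed bounds of the theorem follow from \eqref{eq:eta}, \eqref{eq:either} and \eqref{eq:J}. By \eqref{eq:either}, the values of $f$ at the vertices where $J_1$ fails lie in an interval $[m(f)-1,m(f)+1]$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:three}]
Packing balls of radius one along a diameter gives $w\ge\Delta/3$, so Theorem~\ref{thm:super} applies. By its last assertion, $\Pr(|\Rng(f)|>3)\le ne^{-c\Delta}$. Only two of the at least $2^{n/2}$ homomorphisms take fewer than three values.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:range}]
By \eqref{eq:pack}, $\Psi(2j\rho)\ge\frac12\min\{n,\frac{j-1}3\log n\}$ for all $j$. The upper bound follows from Theorem~\ref{thm:super} with $j$ a large constant. For the lower bound, let $s$ be minimal with $\beta(s)>c\log n$. By Theorem~\ref{thm:known}(c), the range is at least $s$ with probability tending to one, and $\rho\le Cs$ by \eqref{eq:pack}.
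\end{proof}

\head{Infinite graphs}
We drop the standing assumptions for the next two proofs. The first adapts an argument of Hutchcroft \cite{Hut} for critical percolation.

\begin{proof}[Proof of Proposition~\ref{prop:exp}]
Fix $\ell\ge1$ and let $\Pr^\ell_U$ be $\Pr_U$ reweighted by $\prod_{v\in U}\binom{2\ell}{\ell+f(v)/2}$. This amounts to joining each $v\in U$ to the boundary by a new path of length $2\ell$. So Theorem~\ref{thm:known}(a) applies, and $|f|$ is still increasing in $U$. Consequently,
\[ q:=\lim_{U\uparrow V_0}\Pr_U^\ell\big(|f(x)|\ge s+2\big) \]
exists and is the same for all $x\in V_0$.

Let $Q$ be the component of $x$ in $\{|f|\ge2\}$, empty if $f(x)=0$. When $f(x)\ge2$, replace $f$ by $2-f$ on $Q$. The neighbors of $Q$ have value $1$, so the result is a homomorphism, from which $Q$ and $f$ can be recovered. The weight grows by a factor of at least $1+1/\ell$ at each vertex of $Q\cap V_0$. Hence $\E^\ell_U[(1+1/\ell)^{|Q\cap V_0|};f(x)\ge2]\le1$, and by symmetry $\E_U^\ell|Q\cap V_0|\le2\ell$.

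Let $y\in V_0\cap B(x,r)$. On a geodesic from $x$ to $y$, mark $y$ and every $2s$-th vertex, starting with $x$. If $|f|\ge s+2$ at all marked vertices then $y\in Q$. Using Theorem~\ref{thm:known}(a) and letting $U\uparrow V_0$, we obtain
\[ |V_0\cap B(x,r)|\cdot q^{\,r/(2s)+2}\le2\ell. \]
Letting $r\to\infty$ gives $q\le\lambda^{-2s}$. The same bound holds for each fixed $U$, and $\Pr_U^\ell\to\Pr_U$ as $\ell\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
Suppose that $G$ does not have linear growth. If it is unimodular, the bound follows from Proposition~\ref{prop:zero} and \eqref{eq:eta}, since every finite $U$ is admissible by Lemma~\ref{lem:fill}(a). If it is not unimodular, it is localized by Proposition~\ref{prop:exp}. Linear growth is treated in Section~\ref{sec:deloc}.
\end{proof}

\section{Counting Contours}\label{sec:count}

In this section we prove Proposition~\ref{prop:cont}. We first show that the different parts of a cut are well linked to each other, in an electrical sense, within each side. We then count the traces of contours on a sparse random set, and finally turn traces into containers. For $A\subset V$, we write $\cE_A$ for the energy of the edges inside $A$.

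\subsection{Collars}
The \emph{collar} of a side $A$ of a contour is the set of vertices of $A$ within distance $r_0$ of the other side. If $r_0<\infty$, its \emph{pieces} are its connected components. If $r_0=\infty$, the collar is all of $A$, and we regard it as a single piece. The first lemma is a variant of the argument of Babson and Benjamini \cite{BB} on the connectivity of cutsets.

\begin{lemma}\label{lem:pieces}
Each collar has at most three pieces, and only one if $\kappa$ is not long.
\end{lemma}
\begin{proof}
We may assume that $r_0<\infty$. Both sides are then connected. For infinite $G$, this is because $G$ has polynomial but not linear growth, by Theorem~\ref{thm:TT}, and so has one end (see \cite{IS}).

Let $\cH$ be the real vector space of antisymmetric edge functions that sum to zero along every closed walk of length at most $2r_0$, modulo gradients. Let $h:=\dim\cH$. Let $\tilde G$ be the covering graph of $G$ corresponding to the normal subgroup of the fundamental group generated by these closed walks. Automorphisms lift to $\tilde G$, so it is vertex-transitive. Its balls of radius $r_0$ have $\beta(r_0)\le r_0^{5/2}$ vertices. By Theorem~\ref{thm:TT}, $\tilde G$ has at most quadratic growth.

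If $h\ge j$, choose closed walks $c_1,\dots,c_j$ at a vertex $o$ that define linearly independent functionals on $\cH$. Follow $c_1^{a_1}\cdots c_j^{a_j}$, with $1\le a_i\le m$, by a fixed geodesic to a point of $B(o,m)$. Elements of $\cH$ lift to gradients on $\tilde G$, so the lifts of these $m^j\beta(m)$ walks, each of length $O(m)$, have distinct endpoints. Thus $h\le2$. If $G$ is infinite then $\beta(m)>m^{3/2}$ for $m\ge r_1$, by Theorem~\ref{thm:TT}, and so $h=0$.

Let $Q_1,\dots,Q_q$ be the pieces of the collar of $A$. Each contains an endpoint of an edge of the cut. Let $\theta_i$ count, with sign, the crossings of the cut edges that end in $Q_i$. Every excursion into $A$ of a closed walk of length at most $2r_0$ stays in one piece, so $\theta_i$ defines an element of $\cH$. For each $i\ge2$ there is a closed walk that enters $A$ through $Q_i$, leaves through $Q_1$, and crosses the cut nowhere else. So $\theta_2,\dots,\theta_q$ are independent in $\cH$, and $q\le h+1$.

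It remains to show that $\kappa$ is long if $G$ is finite and $q\ge2$. The fundamental cycles of a breadth-first tree span the cycle space, so some cycle $c_0$ of length at most $2\diam(G)+1$ has $\theta_2(c_0)\ne0$. Consider the function $\gamma\mapsto\theta_2(\gamma c_0)$ on $\Aut(G)$. Its left translates span a space of dimension at most $h\le2$, so the supports of two of them cover the group. Hence, for uniform $\gamma$, the cycle $\gamma c_0$ meets the cut with probability at least $1/2$. Applying \eqref{eq:flux} to $\omega(e):=\Pr(e\in\gamma c_0)$ gives $\frac12\le2|c_0|\kappa/n$. Thus $\kappa\ge w/12$, which is long.
\end{proof}

\begin{lemma}\label{lem:link}
Let $A$ be a side of a contour. Let $u\colon A\to[0,1]$ be constant outside a finite set, with values in $\{0,1\}$ at the vertices adjacent to the other side. If $u$ takes both values $0$ and $1$ on one piece of the collar, then $\cE_A(u)\ge c$.
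\end{lemma}
\begin{proof}
Extend $z:=u(1-u)$ by zero outside $A$. Then $\cE(z)\le\cE_A(u)$, so $z^2\le C\cE_A(u)$ on the collar by Lemma~\ref{lem:res}. If $\cE_A(u)$ is small, it follows that $u$ avoids $[\frac14,\frac34]$ on the collar, and that it changes by less than $\frac12$ along each edge of $A$. Then $\mathbf 1_{\{u>1/2\}}$ is constant on each component of the collar. It takes the same value on all infinite components. So it is constant on each piece, a contradiction.
\end{proof}

\subsection{Traces}
Let $p:=\Delta^{-1/2}$. Select each vertex independently with probability $p$. Let $R$ consist of the selected vertices, together with $N(v)$ for every $v$ that has no selected neighbor. The law of $R$ is invariant, every vertex has a neighbor in $R$, and $\Pr(v\in R)\le p+\Delta e^{-\sqrt\Delta}\le2p$. Let $H$ be the graph on $R$ in which two vertices are adjacent when their distance in $G$ is at most $5$.

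The \emph{trace} of a contour $X$ is $R\cap D(X)$. Let $\Pi_H$ be the set of edges of $H$ between the two sides, and call their endpoints \emph{terminals}. There are at most $\Delta^C\kappa$ such edges, and all terminals lie in the collars.

Every vertex of a side $A$ belongs to a ball of radius one contained in $A$. So there is a map $\pi\colon V\to R$ that fixes $R$, preserves the sides, and moves each vertex by at most $2$. It maps adjacent vertices of $G$ to equal or adjacent vertices of $H$. In particular, it maps connected sets to connected sets, and endpoints of $\Pi(X)$ to terminals.

Say that $R$ is \emph{good} for $X$ if
\begin{equation}\label{eq:good}
\sum_{e\in\Pi_H}\Res_H(e)\le80p\kappa\qquad\text{and}\qquad|N(X)\setminus N(R\cap X)|\le12\kappa.
\end{equation}

\begin{lemma}\label{lem:good}
For each contour $X$, the set $R$ is good with probability at least $1/2$.
\end{lemma}
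\begin{proof}
For $\delta>0$, let $\mathsf g:=(\mathsf L_H+\delta)^{-1}$, where $\mathsf L_H$ is the Laplacian of $H$. For adjacent $u,v\in R$ put $\alpha(u,v):=\mathsf g(u,u)-\mathsf g(u,v)$. This is non-negative by the maximum principle, and $\sum_v\alpha(u,v)=1-\delta\mathsf g(u,u)\le1$. Moreover,
\[ \alpha(u,v)+\alpha(v,u)=\sup_\varphi\frac{(\varphi(u)-\varphi(v))^2}{\cE_H(\varphi)+\delta\|\varphi\|_2^2}, \]
where $\varphi$ is finitely supported, and this increases to $\Res_H(u,v)$ as $\delta\downarrow0$.

Give weight $\alpha(u,v)$ to a uniform geodesic of $G$ from $u$ to $v$, and let $\omega(e)$ be the expected total weight of the paths using $e$. By mass transport, $\sigma\le10\Pr(u\in R)\le20p$. The path associated with an edge of $\Pi_H$ meets $\Pi(X)$. So \eqref{eq:flux} and monotone convergence bound the mean of the first quantity in \eqref{eq:good} by $20p\kappa$.

A vertex of $N(X)\setminus N(R\cap X)$ is an endpoint of $\Pi(X)$. Of the at most $\Delta\kappa$ endpoints in $N(X)$, at most $2\kappa$ have fewer than $\Delta/2$ neighbors in $X$. So the second quantity has mean at most $2\kappa+\Delta\kappa e^{-p\Delta/2}\le3\kappa$. Markov's inequality completes the proof.
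\end{proof}

Fix $x$ and $\kappa\ge\Delta/28$. Let $M:=n$ if $\kappa$ is long and $M:=\lceil C\kappa^3\rceil$ otherwise. By Lemma~\ref{lem:iso}, $|D(X)|\le M$ for all $X\in\cX(x,\kappa)$.

\begin{lemma}\label{lem:traces}
Fix $R$. The contours in $\cX(x,\kappa)$ for which $R$ is good have at most $M^C\exp(Cp\kappa\log\Delta)$ distinct traces.
\end{lemma}
\begin{proof}
If $G$ is infinite, identify all vertices of $H$ outside a ball about $x$ of radius $M+10$. This makes $H$ finite and does not increase resistances. For each contour in $\cX(x,\kappa)$, removing $\Pi_H$ now splits $H$ into exactly two components. Let $\mathcal T$ be a uniform spanning tree of $H$. We claim that if $R$ is good for $X$ then
\begin{equation}\label{eq:once}
\Pr\big(|\mathcal T\cap\Pi_H|=1\big)\ge M^{-C}\exp(-Cp\kappa\log\Delta).
\end{equation}

Let us first deduce the lemma. Fix a tree in $H$ with between $\min\{M+1,|V(H)|\}$ and $M+\Delta^3$ vertices that contains $R\cap B(x,2)$. It meets both sides of each contour, so each $\Pi_H$ contains one of its edges. On the event in \eqref{eq:once}, the unique edge of $\mathcal T\cap\Pi_H$ is uniform in $\Pi_H$. For a fixed edge $e$, the events $\{\mathcal T\cap\Pi_H=\{e\}\}$ are disjoint for distinct cuts. So at most $\Delta^C\kappa M^C\exp(Cp\kappa\log\Delta)$ of our cuts contain $e$. Each cut corresponds to at most two traces, and $\Delta,\kappa\le M$. The lemma follows.

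We turn to \eqref{eq:once}. Write $\cE_H=\cE_{\rm cut}+\cE_{\rm off}$, where $\cE_{\rm cut}$ is the energy of the edges of $\Pi_H$. Let $1=\lambda_1>\lambda_2\ge\dots\ge0$ be the eigenvalues of $\cE_{\rm cut}$ relative to $\cE_H$, on functions modulo constants. By the weighted matrix-tree theorem, $\E\,s^{|\mathcal T\cap\Pi_H|}=\prod_j(1-\lambda_j+s\lambda_j)$. Hence
\begin{equation}\label{eq:det}
\Pr\big(|\mathcal T\cap\Pi_H|=1\big)=\prod_{j\ge2}(1-\lambda_j),\qquad\text{while}\qquad\sum_j\lambda_j=\sum_{e\in\Pi_H}\Res_H(e)\le80p\kappa.
\end{equation}
The eigenvalues not exceeding $\frac12$ contribute at least $e^{-160p\kappa}$ to the product. There are at most $J:=\lceil160p\kappa\rceil$ others, and we must show that they are not too close to $1$.

Choose a reference terminal in each piece of the two collars that contains a terminal, and let $q$ be their number. By Lemma~\ref{lem:pieces}, $q\le6$, and $q=2$ unless $\kappa$ is long. Let $\|u\|_2$ and $\|u\|_\infty$ denote norms taken over the terminals only. We show that
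\begin{equation}\label{eq:nash}
\|u\|_\infty^4\le\Delta^C\,\|u\|_2^2\,\cE_{\rm off}(u)\qquad\text{if $u$ vanishes at the reference terminals.}
\end{equation}
Let $y$ be a terminal in a side $A$, say with $u(y)>0$. Let $0=a_0<a_1<\dots<a_k=u(y)$ be all the values in $[0,u(y)]$ that $u$ takes at terminals of $A$. Let $u_i$ be $u$ truncated to $[a_{i-1},a_i]$. The function $(u_i\circ\pi-a_{i-1})/(a_i-a_{i-1})$ on $A$ satisfies the assumptions of Lemma~\ref{lem:link}. Each edge of $H$ is the image under $\pi$ of at most $\Delta^C$ edges of $G$. Therefore $(a_i-a_{i-1})^2\le\Delta^C\cE_{\rm off}(u_i)$. Since $\sum_i\cE_{\rm off}(u_i)\le\cE_{\rm off}(u)$, the Cauchy--Schwarz inequality gives
\[ u(y)^2=\sum_i(a_i+a_{i-1})(a_i-a_{i-1})\le2\|u\|_2\big(\Delta^C\cE_{\rm off}(u)\big)^{1/2}, \]
which is \eqref{eq:nash}.

Now let $j\ge q$ satisfy $\lambda_j>\frac12$. On the span of the constants and the first $j$ eigenfunctions,
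\[ \cE_{\rm off}(u)\le(1-\lambda_j)\cE_H(u)\qquad\text{and}\qquad\cE_H(u)\le2\cE_{\rm cut}(u)\le\Delta^C\|u\|_2^2. \]
In particular, restriction to the terminals is injective on this span. The functions in it that vanish at the reference terminals form a space of dimension at least $m:=j+1-q$. Any $m$-dimensional subspace of $\mathbb R^b$ contains a vector $u\ne0$ with $\|u\|_\infty^2\ge\frac mb\|u\|_2^2$, namely the projection of a suitable coordinate vector. Here $b\le\Delta^C\kappa$, so \eqref{eq:nash} yields
\[ 1-\lambda_j\ge\Big(\frac{j+1-q}{\Delta^C\kappa}\Big)^2. \]
The product of these bounds is at least $\big(J!/(\Delta^C\kappa)^J\big)^2\ge\Delta^{-CJ}$, as $J\ge p\kappa$.

There remain the at most four indices $2\le j<q$, which are present only when $M=n$. If $u$ vanishes at one vertex of each side, then $u^2\le n\,\cE_{\rm off}(u)$ everywhere, so $\cE_{\rm cut}(u)\le4n^3\cE_{\rm off}(u)$. By the min-max principle, $1-\lambda_j\ge1/(5n^3)$ for $j\ge2$. Substituting all these bounds in \eqref{eq:det} proves \eqref{eq:once}.
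\end{proof}

\subsection{Containers}
The refinement below is Sapozhenko's \cite{Sap,Gal}, and the use of a reference contour in the last step is taken from Kahn and Park \cite{KP}.

\begin{proof}[Proof of Proposition~\ref{prop:cont}]
Counting connected sets gives $|\cX(x,\kappa)|\le\Delta^{2M}$. So by Lemma~\ref{lem:good} there are at most $2M\log_2\Delta+1$ realizations of $R$ such that each $X\in\cX(x,\kappa)$ has a good one among them. Given $X$ and a good $R$, put $\psi:=\sqrt\Delta$ and construct sets $F\subset N(X)$ and $S\supset X$ as follows.

\begin{enumerate}[(1)]
\item Start with $F:=N(R\cap X)$. While some $v\in X$ has more than $\psi$ neighbors outside $F$, add $N(v)$ to $F$. By \eqref{eq:good}, this takes at most $12\kappa/\psi$ steps.
\item Let $S$ be the set of vertices of $V_0$ with at most $\psi$ neighbors outside $F$. Then $X\subset S$. Each vertex of $S\setminus X$ meets at least $\Delta-\psi$ edges of the cut, so $|S\setminus X|\le2\kappa$.
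\item While some $v\in V_1\setminus N(X)$ has more than $\psi$ neighbors in $S$, remove $N(v)$ from $S$. This takes at most $2\kappa/\psi$ steps.
\item Add to $F$ all vertices with more than $\psi$ neighbors in $S$. These lie in $N(X)$.
\end{enumerate}
At the end, each vertex of $S$ has at most $\psi$ neighbors outside $F$, and each vertex of $V_1\setminus F$ has at most $\psi$ neighbors in $S$. An edge from $S$ to $V_1\setminus F$ meets $S\setminus X$ or $N(X)\setminus F$. Counting the edges that meet $S$ gives $\Delta|S|\le\Delta|F|+14\psi\kappa$, and so
\begin{equation}\label{eq:SF}
|S|\le|F|+\kappa/100.
\end{equation}

The pair $(F,S)$ is determined by $R$, the trace, and the at most $14p\kappa$ vertices chosen in steps (1) and (3). Each chosen vertex is adjacent to an endpoint of the cut, so it is within distance $3$ of a terminal. Given the trace, this leaves at most $\Delta^C\kappa$ candidates. By Lemma~\ref{lem:traces}, the number of pairs is therefore at most
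\[ M^C\exp(Cp\kappa\log\Delta)\le2^{\kappa/400}. \]
Here we used that $\kappa\ge\Delta_0/28$, and that $M\le e^{\kappa/L}$ when $\kappa$ is long.

Fix a pair $(F,S)$ and consider the contours that produce it. Those with $|N(X)|\ge|S|+\kappa/100$ form one subfamily, with container $(S,\kappa/100)$. Each remaining contour $X$ forms its own subfamily, with container $(X,\kappa)$. By \eqref{eq:SF}, the remaining contours satisfy $|N(X)\setminus F|\le\kappa/50$.

To count them, fix one, $X^*$. For another one, $X$, choose a neighbor in $X$ of each vertex of $N(X)\setminus N(X^*)$. This gives a set $Y\subset S\setminus X^*$ with $|Y|\le\kappa/50$ and
\[ N(X)=F\cup\big(N(X)\cap N(X^*)\setminus F\big)\cup N(Y). \]
Since $N(X)$ determines $X$, the number of remaining contours is at most
\[ 2^{\kappa/50}\sum_{i\le\kappa/50}\binom{2\kappa}{i}\le2^{\kappa/2}. \]
Altogether, $\sum_\cA2^{-a_\cA}\le2^{\kappa/400}\big(2^{-\kappa/100}+2^{-\kappa/2}\big)\le2^{-\kappa/200}$.
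\end{proof}

\section{Delocalization}\label{sec:deloc}

In this section we prove Theorem~\ref{thm:sub} and complete the proof of Theorem~\ref{thm:infinite}. Both follow from a bound that holds on every finite graph.

\begin{prop}\label{prop:cuts}
Let $G$ be finite and let $f$ be uniform in $\Hom(G,x)$. Let $A_1,\dots,A_k$ be sets containing $x$ but not $y$, whose edge boundaries $\Pi_1,\dots,\Pi_k$ are disjoint. If the edges of $\Pi_j$ have $m_j$ endpoints in total, then
\[ \Var(f(y))\ge\sum_{j=1}^k2^{2-m_j}. \]
\end{prop}
\begin{proof}
Orient $\Pi_j$ away from $A_j$, and call it a \emph{jump} if the increments of $f$ along its edges are all equal. The sign of a jump can be reversed by adding $\pm2$ to $f$ outside $A_j$, and this changes no other increment. So, given the set of jumps and the increments on all other edges, the signs of the jumps are independent and uniform. Hence $\Var(f(y))$ is at least the expected number of jumps.

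Fix $j$. For a vector $g$ of odd integers indexed by $\Pi_j$, let $\Omega(g)$ be the set of integer functions that vanish at $x$ and have increments $g$ on $\Pi_j$ and $\pm1$ elsewhere. The map $f\mapsto2\cdot\mathbf 1_{V\setminus A_j}-f$ shows that $|\Omega(g)|=|\Omega(2-g)|$.

The parity of $f(v)$ is fixed, so we may encode $f$ by $\lfloor f/2\rfloor$. In these coordinates each constraint confines the difference of two coordinates to an interval with integer endpoints. The average of elements of $\Omega(g)$ and $\Omega(2-g)$ satisfies the constraints of $\Omega(1)$, and hence so do its floor and ceiling. By Theorem~\ref{thm:PL}, $|\Omega(g)|\le|\Omega(1)|$.

The increments on $\Pi_j$ are determined by those on a spanning forest of $\Pi_j$, so they take at most $2^{m_j-1}$ values. The two constant values are the most likely ones. Thus $\Pi_j$ is a jump with probability at least $2^{2-m_j}$.
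\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
Let $d(x,y)=\diam(G)$ and take $A_j:=B(x,j)$ for $0\le j<\diam(G)$. Then $\sum_jm_j\le2n$, so by convexity $\Var(f(x)-f(y))\ge\diam(G)4^{-w}$. The atoms of a log-concave law on $\Z$ with variance $s^2$ are at most $C/s$ (see \cite{BMM}). The bound on the range now follows from Theorem~\ref{thm:known}(b).
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:infinite}]
Suppose that $G$ has linear growth. Let $x\in V_0$ and $U:=V_0\cap B(x,2r)$, and identify the vertices of $V_0\setminus U$ to a single vertex $y$. Proposition~\ref{prop:cuts}, applied to the balls $B(x,j)$ with $j<r$, shows that the variance of $f(x)$ under $\Pr_U$ is at least $r4^{-\beta(r)/r}$. This tends to infinity, so by log-concavity the laws of $f(x)$ are not tight.
\end{proof}

\begin{remark}
Regularity cannot replace transitivity in Corollary~\ref{cor:three}. Arrange $\Delta$ copies of $K_{\Delta,\Delta}$ in a row. For each two consecutive copies, delete an edge from each and add two edges between them, so that the graph stays regular and bipartite. Then $n=2\Delta^2$, while Proposition~\ref{prop:cuts} gives variance at least $(\Delta-1)/4$ between the two ends.
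\end{remark}

\section{Discussion and Open Problems}

\subsection{Small degree}
In small degree, quadratic growth does not guarantee localization, as $\Z^2$ shows, while exponential growth does, by Proposition~\ref{prop:exp}. Heller and Spinka \cite{HS} showed that transience does not imply localization on general graphs. We expect that it does under transitivity.

\begin{conj}
Every transient vertex-transitive bipartite graph is localized.
\end{conj}

Theorem~\ref{thm:infinite} proves this for all but finitely many degrees.

\subsection{The critical regime}
Theorems~\ref{thm:super} and \ref{thm:sub} leave open the widths between $\frac12\log_2n$ and $C_0\log n$. For $T_{n,d}$, Peled and Spinka \cite{PS} described the critical range through a simple random walk bridge with a biased Poisson number of steps. It would be interesting to know whether every sequence of vertex-transitive graphs of large degree has a critical window in which the macroscopic level surfaces follow such a bridge. The best constant in Corollary~\ref{cor:three} is also unknown.

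\end{document}
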